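\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tG}{\widetilde G}
\newcommand{\tA}{\tilde A}
\newcommand{\T}{\mathsf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\ff}{\mathbf f}
\newcommand{\yy}{\mathsf y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
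\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Smooth transfer for orthogonal groups]{Smooth Transfer for the Orthogonal Gan--Gross--Prasad Trace Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{MW}, Mao and Wan propose a comparison of relative trace formulas for the Gan--Gross--Prasad period on $SO(2n+1)\times SO(2n)$. They prove the fundamental lemma for the unit element and conjecture the existence of smooth transfer. We prove that smooth transfer exists in both directions, for every $n$ and every non-archimedean local field of characteristic $0$, dyadic fields included.

The obstruction to transfer is a space of invariant distributions. We show that it vanishes by the method that Mezer \cite{Mez} used for multiplicity one theorems in positive characteristic. Automorphisms of the form $(X,w)\mapsto(X,g(X)w)$ take the place of Harish-Chandra descent, and each fiber of the characteristic polynomial is treated one conjugacy class at a time. On the linear side the distributions have coefficients in an exceptional representation of a metaplectic group, and the last step is an inequality for its exponents.
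\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic $0$, and let $n\ge1$. For a quadratic space $W$ of dimension $2n$ put $V_W=W\oplus Fe$, where $e\perp W$ and $\ip ee=1$. Call $\gamma\in SO(V_W)$ \emph{regular} if $e$ is a cyclic vector for $\gamma$. Let $W$ run over the isometry classes of such spaces. For $f=(f_W)\in\bigoplus_W\Sc(SO(V_W))$ and regular $\gamma\in SO(V_W)$ put
$$I(f,\gamma)=\int_{O(W)}f_W(h^{-1}\gamma h)\,dh.$$
These are the local orbital integrals for the Gan--Gross--Prasad period on $SO(V_W)\times SO(W)$.

Mao and Wan \cite{MW} compare them with a second family, which we now describe. Let $\tG_n$ be the Kazhdan--Patterson double cover of $G_n=GL_n(F)$, let $s$ be the section of \cite{BLS}, and let $(\cdot,\cdot)$ be the Hilbert symbol. For $h\in G_n$, and $\tA\in\tG_n$ lying over $A$, put
$$\T_h\tA=(\det A,\det h)\,\tilde h^{-1}\tA\tilde h.$$
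Fix a non-trivial character $\psi$ of $F$. Up to a scalar, the exceptional representation $\theta_{2n}$ of $\tG_{2n}$ has one functional $\ell$ on which $u(Z)=\sm1Z01$ acts by $\psi(\tr Z)$. Let $\cK_n$ be the space of the functions
$$\cB_\xi(\tA)=|\det A|^{-(2n-1)/4}\,\ell\big(\theta_{2n}(\tA\oplus1)\xi\big),\qquad \xi\in\theta_{2n}.$$

Write $F^n$ for column vectors and $F_n$ for row vectors. For $z=(A,v,r)\in M_n\times F^n\times F_n$ put $B=A+vr-1$. Call $z$ \emph{regular} if $v$ and $r$ are cyclic for $A$ and both $A$ and $B$ are invertible. Call a matrix \emph{Hessenberg} if it has ones on the subdiagonal and zeros below it. Every regular $z$ is conjugate to one with $v=e_1$ and $A$ Hessenberg, and then $B$ is Hessenberg too. For such a representative and $\ff\in\cK_n\otimes\cK_n\otimes\Sc(F^n\times F_n)$ put
$$J(\ff,z)=\int_{G_n}\ff\big(\T_hs(A),\T_hs(B),h^{-1}v,rh\big)\,dh.$$

Let $P_A$ be the characteristic polynomial of $A$, and put $\yy=(2+\gamma+\gamma^{-1})/4$. We say that $\gamma$ and $z$ \emph{match} if
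\begin{equation}\label{match}
\det(x-\gamma)=(x-1)(4x)^nP_A\Big(\frac{(x+1)^2}{4x}\Big),\qquad rA^jv=\ip{(1-\yy)\yy^je}{e}\quad(j\ge0).
\end{equation}
This is a bijection between the regular orbits on the two sides. The following is the main theorem of the paper.

\begin{theorem}\label{main}
For every $\ff$ there is an $f$, and for every $f$ there is an $\ff$, such that $I(f,\gamma)=J(\ff,z)$ for all matching regular $\gamma$ and $z$.
\end{theorem}

We deduce it from a Lie algebra version, Theorem \ref{lie}, which is in turn a vanishing statement for invariant distributions.

\begin{remark}
In \cite{MW} the linear test data include a function on $G_{2n}$. It acts on the tensor product and is absorbed here into $\ff$, which may be a finite sum of pure tensors. We have fixed the sign of $J$ by the rule above and have not compared it term by term with the conventions of \cite{MW}. The theorem is not sensitive to this rule. It is unaffected by changing Haar measures, or by multiplying $J$ by a non-zero function of the isometry class of $W$. By Lemma \ref{tame}, one may also use any continuous family of representatives with cyclic $v$, defined over the whole space of invariants, and any tame lifts of $A$ and $B$.
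\end{remark}

\subsection{A corollary of the main theorem}
The comparison in \cite{MW} is made for one discriminant at a time. Under \eqref{match} the discriminant of $W$ is the square class of $\det A\det B$ (Lemma \ref{orbits}). So we obtain the following.

\begin{corollary}
Fix $\delta\in F^\times/F^{\times2}$. Smooth transfer exists in both directions between the spaces $W$ of discriminant $\delta$ and the regular data $z$ with $\det A\det B\in\delta$.
\end{corollary}

This is the non-archimedean part of the first of the steps that \cite{MW} lists as remaining for the comparison. We do not treat archimedean fields or the other steps.

\subsection{Comparison with previous works}
A comparison of this type in rank one is due to Krishna \cite{Kri}. In general rank, \cite{MW} proves the matching of the unit elements when the residue field has odd cardinality greater than $3$. For unitary groups smooth transfer is a theorem of W.~Zhang \cite{Zha}. We take from that paper, and from \cite{Jac}, the plan of combining an induction with Fourier transforms. We now list the steps and their sources.

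Sections \ref{reform} and \ref{cayley} pass to two Lie algebra models, one even and one odd. These models, and the use of two Cayley transforms, come from \cite{MW}, where they are applied to the unit elements. We need them for all test functions.

In Section \ref{fourier} we compare two actions of the metaplectic group, in the manner of \cite{BP}. The comparison of the first action is in \cite{MW} for odd residual characteristic, and we include a proof that covers all cases. We also need a second action, which is the Fourier transform on the orthogonal Lie algebra on one side and a Weyl element of $\tG_{2n}$ on the other.

Sections \ref{auto} and \ref{strat} rest on the idea of Mezer \cite{MezGL,Mez}. His automorphisms $\rho_g$, together with the automorphisms $\mu_\lambda$ of \cite{AGRS}, make it possible to stratify an arbitrary fiber of the characteristic polynomial without descending to a centralizer. The new point is that both families have counterparts on the metaplectic side which respect transfer. As a result we never restrict $\theta_{2n}$ to a group over an extension of $F$.

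In Section \ref{single} we treat a single stratum. The nilpotent orthogonal case is a homogeneity argument like those of \cite{AGRS,SZ}. The invertible case and the nilpotent linear case need new arguments. In \cite{AGRS,Mez} the distributions on a stratum only have to be invariant under an involution, while here they have to vanish.

\section{Preliminaries and Notation}\label{prelim}

We write $[c]$ for the square class of $c\in F^\times$. We use the $l$-spaces and $l$-sheaves of \cite{BZ}. A distribution is a linear functional on the compactly supported sections of an $l$-sheaf.

We use two standard tools \cite[\S\S1.4, 1.5]{Ber}. The \emph{localization principle} says that a non-degenerate $\Sc(Y)$-module vanishes over an open subset of $Y$ if its stalks there vanish. \emph{Frobenius descent} applies to an equivariant $l$-sheaf on a space lying over $G/H$, with $G$ and $H$ unimodular. It identifies the $G$-coinvariants of the sections with the $H$-coinvariants of the sections on the fiber. It respects supports, orbital integrals, and equivariant operators that act along the fibers.

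\subsection{Weil representations}
Let $\Mp$ be the metaplectic double cover of $SL_2(F)$, and let $\mathbf n(t)$ be the canonical lift of $\sm1t01$. The conjugates of the elements $\mathbf n(t)$ generate $\Mp$. For a quadratic space $(E,q)$ we normalize the Weil representation on $\Sc(E)$ so that $\mathbf n(t)$ multiplies by $\psi(tq)$. Up to scalars of absolute value $1$, a Weyl element acts by the Fourier transform and the diagonal torus acts by $\varphi(w)\mapsto|t|^{\dim E/2}\varphi(tw)$. The representation is genuine if $\dim E$ is odd.

Let $L$ be an \'etale $F$-algebra and $y\in L^\times$, and put $K=L[x]/(x^2-y)$. Let $\mathcal I$ be the space of the functions
\begin{equation}\label{hyp}
\beta\mapsto\int_{L^\times}\Phi(l^{-1},\beta l)\,(l,y)_L\,d^\times l\qquad(\Phi\in\Sc(L\times L))
\end{equation}
on $L^\times$. For $c\in L^\times$ and $\varphi\in\Sc(K)$ consider also the function
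\begin{equation}\label{ell}
c\,N_{K/L}(w)\mapsto\int_{K^1}\varphi(kw)\,dk,
\end{equation}
extended by zero to $L^\times$.

\begin{theorem}[{\cite[\S\S1, 3 and Theorem 4.6]{JL}}]\label{rankone}
The functions \eqref{ell} lie in $\mathcal I$. There is an action of $SL_2(F)$ on $\mathcal I$ for which \eqref{hyp} and \eqref{ell} are both equivariant, with respect to the Weil representations of $\tr_{L/F}(vr)$ and $\tr_{L/F}(cN_{K/L}w)$.
\end{theorem}

Indeed, when $L$ is a field, $|\beta|^{1/2}\mathcal I$ is the Kirillov model of the principal series $\pi(1,(\cdot,y)_L)$ of $GL_2(L)$. The general case is a tensor product.

\subsection{The double cover}
We use the following facts from \cite{BLS} and \cite[Proposition 0.1.5]{KP}; see also \cite[Chapter 2]{MW}. Let $N_n$ be the upper unitriangular group. Put $\tau(c)=\operatorname{diag}(c,1,\dots,1)$ and $\tilde\tau=s\circ\tau$. Define $\mathsf w\in G_n$ by $\mathsf we_i=e_{i+1}$ for $i<n$ and $\mathsf we_n=(-1)^{n-1}e_1$.
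\begin{enumerate}[label=(C\arabic*)]
\item Unipotent subgroups lift canonically, and we identify them with their lifts. The map $\tilde\tau$ is a homomorphism. An invertible Hessenberg matrix can be written $A=u\,\tau(\det A)\,\mathsf w\,u'$, with $u,u'\in N_n$ polynomial in $A$. Then $s(A)=u\,\tilde\tau(\det A)\,s(\mathsf w)\,u'$.
\item The block embeddings of $G_k$ and $G_m$ in $G_{k+m}$ lift to the covers, and their images commute up to the symbol of the determinants. The maps $\T_h$ form a right action by automorphisms. A block diagonal $h$ acts on each block separately. For $h^\Delta=h\oplus h$ we have $(\tA\oplus1)\tilde h^\Delta=\tilde h^\Delta(\T_h\tA\oplus1)$.
\item For a scalar $c$ we have $\T_c\tA=(c,\det A)\tA$. If $P_A$ is separable and $L=F[A]$, then $\T_l\tA=(l,A)_L\tA$ for $l\in L^\times$.
\end{enumerate}

\subsection{Exceptional representations}
Jacquet modules are not normalized. We take the exceptional representations with trivial determinantal character, and use three published facts.
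\begin{enumerate}[label=(E\arabic*)]
\item Let $Q=MU$ be a parabolic subgroup containing the diagonal torus. On $(\theta_{2n})_U$, the central elements of $M$ with square entries act by $\delta_Q^{1/4}$ (\cite[Theorem I.2.9]{KP}, \cite[Theorem 5.1]{Kab}).
\item Let $n=k+m$. The Jacquet module of $\theta_{2n}$ along the unipotent radical of type $(k,2n-k)$, twisted by a character of rank $k$, is $|\det|^{-k/2}\theta_{2m}$ as a representation of $\tG_{2m}$. This is \cite[Theorem 1.2]{Kap}, which holds in every residual characteristic. The power of $|\det|$ is read off from (E1) for the parabolic of type $(2k,2m)$. The case $m=0$ is the uniqueness of $\ell$.
\item The restriction of $\theta_2$ to $\Mp$ is the sum over square classes $\delta$ of the even Weil representations of $\delta x^2$. If $\xi=(\varphi_\delta)$, then $\cB_\xi(\tilde\tau(\delta x^2))=\varphi_\delta(x)$ \cite{GPS}.
\end{enumerate}

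Split the coordinates of $F^n$ into two sets, of sizes $k$ and $m$, and write matrices in blocks accordingly. For $\tA_1\in\tG_k$, $\tA_2\in\tG_m$, $b\in M_{m\times k}$ and $c\in M_{k\times m}$ put
$$[\tA_1,\tA_2;b,c]=\begin{pmatrix}1&0\\ bA_1^{-1}&1\end{pmatrix}\tA_2\tA_1\begin{pmatrix}1&A_1^{-1}c\\0&1\end{pmatrix},\quad\text{a lift of}\quad\begin{pmatrix}A_1&c\\ b&A_2+bA_1^{-1}c\end{pmatrix}.$$
The next proposition is proved in Appendix \ref{appA}.

\begin{proposition}\label{K}
\begin{enumerate}[label=(\alph*)]
\item The map $\xi\mapsto\cB_\xi$ is injective, so $\tG_{2n}$ acts on $\cK_n$. The space $\cK_n$ does not depend on $\psi$, and it is the space of compactly supported sections of an $l$-sheaf on $M_n$. Left and right translations act smoothly on it. It is stable under the maps $\T_h$. It is also stable under multiplication by functions of $[\det A]$, and this multiplication commutes with the preimage of $SL_{2n}(F)$.
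\item For fixed $\tA_1$, substituting $[\tA_1,\tA_2;b,c]$ gives a surjection
$$\cK_n\to\Sc(M_{m\times k}\times M_{k\times m})\otimes\cK_m.$$
The image of a given $\cB$ is locally constant in $\tA_1$. Let $\Mp$ act on $\cK_n$ through the block $SL_2$ with $\mathbf n(t)\mapsto u(0_k\oplus t1_m)$, on $\cK_m$ through $\mathbf n(t)\mapsto u(t1_m)$, and on the Schwartz space by the Weil representation of $\tr(bA_1^{-1}c)$. Then the surjection is $\Mp$-equivariant.
\item Let $A$ be a partial permutation matrix of corank $m$. The stalk of $\cK_n$ at $A$ is the Jacquet module of $\theta_{2m}$ along $u(M_m)$. Suppose that $g_1^{-1}Ag_2=A$, and let $g_1',g_2'$ be the induced maps on $\operatorname{coker}A$ and $\ker A$. If $g_1,g_2$ are unipotent, then $\cB\mapsto\cB(g_1^{-1}\cdot g_2)$ acts on the stalk as $\theta_{2m}(g_2'\oplus g_1')$. If they are diagonal with square entries, it acts as this operator times a scalar of absolute value $|\det g_2'/\det g_1'|^{-(2m-1)/4}$.
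\end{enumerate}
\end{proposition}

\begin{definition}
Consider a continuous family of matrices $A\in M_n$, and a lift $\tA$ defined where $A$ is invertible. The lift is \emph{tame} if near every parameter value, singular ones included, it has the form $\epsilon\,\tilde g\,\tilde\tau(c)\,\tilde g'$. Here $\tilde g,\tilde g'\in\tG_n$ and $c\in F$ are continuous, and the sign $\epsilon$ depends only on $[\det A]$.
\end{definition}

By (C1), $s$ is tame on Hessenberg matrices. Tameness is preserved by block embeddings, by multiplication by continuous families in $\tG_n$, and by $\T_h$ for continuous $h$.

\begin{lemma}\label{tame}
Two tame lifts of the same family differ locally by a function of $[\det A]$.
\end{lemma}
\begin{proof}
Near an invertible member both lifts are continuous. Consider a singular member. When we evaluate a given $\cB\in\cK_n$ near it, we may treat $\tilde g$ and $\tilde g'$ as constant. By Proposition \ref{K}(b) with $m=1$ and by (E3), $\cB(\tilde g\tilde\tau(c)\tilde g')$ is a function of $[c]$ for small $c$, and every such function occurs. Choose $\cB$ that does not vanish on the first lift, and evaluate it on both.
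\end{proof}

\section{Reformulations of the problem}\label{reform}

For each $N\ge0$ we define two models. From now on $n=\lfloor N/2\rfloor$, except when we speak of Theorem \ref{main}. The space of invariants $\cA_N=F^N$ consists of a monic polynomial $P(y)$ of degree $n$ and moments $m_j$ for $0\le j<N-n$.

In the \emph{orthogonal model} the points are pairs $(X,w)\in\mathfrak o(V)\times V$, where $V$ runs over the isometry classes of quadratic spaces of dimension $N$. The group is $G=O(V)$, and the test space is $\Sc^o_N=\bigoplus_V\Sc(\mathfrak o(V)\times V)$. The invariants are given by
$$\det(x-X)=x^{N-2n}P(x^2),\qquad m_j=\ip{X^{2j}w}{w}.$$
A point is regular if $w$ is cyclic for $X$. We write $I(f)$ for the orbital integral of $f$ on regular points.

In the \emph{linear model} the group is $G=G_n$. There are two cases.
\begin{itemize}
\item For $N=2n$ the points are triples $(A,v,r)$, and $\Sc^l_N=\cK_n\otimes\Sc(F^n\times F_n)$. The invariants are $P=P_A$ and $m_j=rA^jv$.
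\item For $N=2n+1$ the points are matrices $\bA=\sm drvA\in M_{n+1}$, and $\Sc^l_N=\cK_{n+1}$. The group is embedded as $1\oplus G_n$. The invariants are $P=P_A$, $m_0=d$ and $m_{j+1}=rA^jv$.
\end{itemize}
A point is regular if $v$ and $r$ are cyclic for $A$, and $A$ (respectively $\bA$) is invertible. It is \emph{normal} if $v=e_1$ and $A$ is Hessenberg. At a regular normal point put
$$J(\ff)=\int_G\ff(\T_hs(A),h^{-1}v,rh)\,dh,\qquad\text{respectively}\qquad J(\ff)=\int_G\ff(\T_hs(\bA))\,dh.$$
Two normal points of one orbit are conjugate under $N_n$, so by (C1) this depends only on the orbit. The same holds for $J(\ff,z)$ in the introduction.

\begin{lemma}\label{orbits}
In both models, the invariants identify the set of regular orbits with the same dense open subset $\cA_N^{reg}\subset\cA_N$. Likewise \eqref{match} is a bijection of regular orbits, and it takes $[\det A\det B]$ to the discriminant $[(-1)^n\det W]$.
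\end{lemma}
\begin{proof}
A linear point with cyclic $v$ is determined up to conjugacy by its invariants. Its covector is cyclic exactly when the Hankel matrix $(rA^{i+j}v)_{0\le i,j<n}$ is invertible.

If $w$ is cyclic, then $V=F[x]/(x^{N-2n}P(x^2))$, with the form determined by the moments. The even and odd parts are orthogonal, with Gram matrices $(m_{i+j})$ and $-(m_{i+j+1})$. One of them is the Hankel matrix above, up to sign. The determinant of the other is the Hankel determinant times $\pm\det A$, respectively $\pm\det\bA$. This proves the first statement.

For the second, put $Q=P_{A+vr}$. If $\gamma$ is regular, then $V_W$ is the orthogonal sum of $F[\yy]e$ and $(\gamma-\gamma^{-1})F[\yy]e$. By \eqref{match}, the forms on these are, up to a square factor, the Hankel forms of the polar parts of $Q/((y-1)P_A)$ and $-yQ/P_A$. Conversely these forms define $V_W$ and $\gamma$ when they are non-degenerate. The Hankel form of $S/R$, with $R$ monic of degree $d$, has determinant $(-1)^{d(d-1)/2}\prod_{R(y)=0}S(y)$. So the two forms are non-degenerate exactly when $z$ is regular, and the product of their determinants lies in $[(-1)^n\det A\det B]$.
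\end{proof}

Thus $I(f)$ and $J(\ff)$ are locally constant functions on $\cA_N^{reg}$, and identities between them can be checked on a dense subset. Let $\mathbb I_N$ and $\mathbb J_N$ be the spaces they form. Both are modules over the locally constant functions on $\cA_N$, and their elements have bounded support.

\begin{theorem}\label{lie}
For every $N$ we have $\mathbb I_N=\mathbb J_N$.
\end{theorem}

Call a test function in either model \emph{transferable} if its orbital integral lies in $\mathbb I_N\cap\mathbb J_N$. Let $\cD$ be the space of distributions, in either model, that vanish on all transferable functions. They are $G$-invariant, and $\cD$ is a module over the locally constant functions on $\cA_N$. Theorem \ref{lie} is equivalent to the following statement.

\begin{theorem}\label{dist}
In both models $\cD=0$.
\end{theorem}

For $N=0$ this is trivial. We prove it by induction on $N$ in Sections \ref{fourier}--\ref{single}.

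\section{Separation of eigenvalues, and passage to the Lie algebra}\label{cayley}

In this section we show that Theorem \ref{lie} implies Theorem \ref{main}. The integrals $I(f,\gamma)$ and $J(\ff,z)$ are functions of the invariants $(P_A,(rA^jv)_{j<n})\in F^{2n}$. They have bounded support, and each family is a module over the locally constant functions on $F^{2n}$. By a partition of unity it is enough to compare the two families near one point of $F^{2n}$, regular or not.

Write the polynomial at that point as $y^kP_1^*$ with $P_1^*(0)\ne0$, and put $m=n-k$. By Hensel's lemma, on a neighborhood $\Omega$ we have a continuous factorization $P_A=P_0P_1$ into coprime monic factors of degrees $k$ and $m$, with $P_0(1)P_1(0)\neq0$.

\subsection{The orthogonal side}
By Frobenius descent we may let $e$ vary over the vectors of norm $1$, and replace $O(W)$ by $O(V_W)$. Over $\Omega$ the factorization gives a $\gamma$-stable orthogonal decomposition $V_W=V_0\oplus V_1$, of dimensions $2k$ and $2m+1$. Give each $V_i$ the \emph{negative} of the induced form, let $w_i$ be the components of $e$, and put
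$$X_0=\frac{\gamma+1}{\gamma-1}\Big|_{V_0},\qquad X_1=\frac{\gamma-1}{\gamma+1}\Big|_{V_1},\qquad\text{so that}\quad X_0^2=\frac{\yy}{\yy-1},\quad X_1^2=\frac{\yy-1}{\yy}.$$
The invariants $(a_0,a_1)$ of the pairs $(X_i,w_i)$ identify $\Omega$ with an open subset $\Omega'$ of the hypersurface $m_0(a_0)+m_0(a_1)=-1$ in $\cA_{2k}\times\cA_{2m+1}$. Regular points correspond to pairs of regular points. The Cayley transforms are equivariant homeomorphisms onto open sets, and every pair $(V_0,V_1)$ with a point over $\Omega'$ occurs. Apply Frobenius descent to the space of decompositions. We find that locally the functions $I(f,\cdot)$ are exactly the restrictions to $\Omega'$ of the elements of $\mathbb I_{2k}\otimes\mathbb I_{2m+1}$.

\subsection{The linear side}
By Proposition \ref{K}(b) we may regard $\ff$ as an element of $\cK_n\otimes\cK_{n+1}$, evaluated at $\tA$ and at
$$\tilde\bB=[\tilde\tau(-1),\tilde B;v,r],\qquad\text{a lift of}\quad\bB=\begin{pmatrix}-1&r\\ v&A-1\end{pmatrix}.$$
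By Frobenius descent we may restrict to $A=A_0\oplus A_1$ with $P_{A_i}=P_i$, and to the group $G_k\times G_m$. The blocks $A_1$ of $A$ and $D=A_0-1$ of $\bB$ are invertible. The Schur complement of $D$ is
$$\bB_1=\begin{pmatrix}d_1&r_1\\ v_1&A_1-1\end{pmatrix},\qquad d_1=-1-r_0D^{-1}v_0.$$
By Proposition \ref{K}(b), the test functions over $\Omega$ are spanned by the restrictions of the products
$$\cB_0(\tA_0)\,\varphi_1(\tA_1)\,\varphi_0(\tilde D)\,\Phi(v_0,r_0)\,\cB_1(\tilde\bB_1).$$
Here $\cB_0\in\cK_k$ and $\cB_1\in\cK_{m+1}$, the function $\Phi$ is Schwartz, and the $\varphi_i$ are genuine, locally constant and compactly supported. Change variables to
$$(\tilde C_0,v_0,r_0')=(\tA_0\tilde D^{-1},\,v_0,\,r_0D^{-1}),\qquad\tilde\bC_1=\tilde\bB_1(1\oplus\tA_1)^{-1}.$$
This change is equivariant by (C2). Right translation acts smoothly on $\cK_k$ and $\cK_{m+1}$, so the test functions become the restrictions of the elements of $\Sc^l_{2k}\otimes\Sc^l_{2m+1}$.

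By \eqref{match} we have $r_ig(A_i)v_i=-\ip{(1-\yy)g(\yy)w_i}{w_i}$ for every polynomial $g$, where the form is that of $V_i$. It follows that $(C_0,v_0,r_0')$ and $\bC_1$ have the invariants $a_0$ and $a_1$.

It remains to compare signs. Over $\Omega'$, including its non-regular points, choose continuous normal points $(C_0,e_1,r_0')$ and $\bC_1$. They define a family $(A,v,r)$ in which $v$ is cyclic, because $P_0$ and $P_1$ are coprime. A continuous $h\in G_n$ takes this family to Hessenberg form. Locally choose continuous lifts $\tilde D$ and $\tA_1$. Then $s(C_0)$ and $s(\bC_1)$ determine tame lifts of $A$ and $\bB$, and these stay tame under $\T_h$.

The lifts $s(A)$ and $[\tilde\tau(-1),s(B);v,r]$ used in the definition of $J(\ff,z)$ are also tame. By Lemma \ref{tame}, the two normalizations differ locally by a function of $[\det A]$ and $[\det\bB]$. Locally this is a function of $[\det C_0]$ and $[\det\bC_1]$, so it preserves $\mathbb J_{2k}\otimes\mathbb J_{2m+1}$ by Proposition \ref{K}(a).

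Hence locally the functions $J(\ff,\cdot)$ are exactly the restrictions to $\Omega'$ of the elements of $\mathbb J_{2k}\otimes\mathbb J_{2m+1}$. So Theorem \ref{lie} implies Theorem \ref{main}.

\section{The induction step and Fourier transforms}\label{fourier}

We define two actions $\sigma_1,\sigma_2$ of $\Mp$ on each test space. Both commute with $G$.
\begin{itemize}
\item In the orthogonal model, $\sigma_1$ is the Weil representation of $\ip ww$, and $\sigma_2$ is that of $\frac12\tr X^2$.
\item In the even linear model, $\sigma_1$ is the Weil representation of $rv$. The action $\sigma_2$ is through the block $SL_2\subset G_{2n}$ with $\mathbf n(t)\mapsto u(t1_n)$.
\item In the odd linear model, they are the actions through the block copies of $SL_2$ in $G_{2n+2}$ with $\mathbf n(t)\mapsto u(t\oplus0_n)$ and $\mathbf n(t)\mapsto u(0\oplus t1_n)$.
\end{itemize}
In every case $\sigma_1(\mathbf n(t))$ multiplies by $\psi(tm_0)$, and $\sigma_2(\mathbf n(t))$ multiplies by $\psi(t\Sigma)$, where $\Sigma$ is the sum of the roots of $P$. For odd $N$ the action $\sigma_1$ is genuine.

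\begin{lemma}\label{res}
Let $N\ge1$ and $t\in F^\times$. There is an identification of $\{m_0=t\}\subset\cA_N$ with $\cA_{N-1}$, preserving regularity, with the following property. In each model there is a surjection from the coinvariants at level $N$ to those at level $N-1$. It induces restriction on orbital integrals, and it takes $\sigma_2$ to the diagonal action $\sigma_1\sigma_2$.
\end{lemma}
\begin{proof}
Primes denote objects of level $N-1$.

In the orthogonal model, Witt's theorem and Frobenius descent let us fix $w$ of norm $t$. Write $V=Fw\oplus V'$, where the form on $w^\perp$ is $-t\ip\cdot\cdot'$. Then $X$ corresponds to a pair $(X',w')$ by
$$Xw=w',\qquad Xu=X'u+\ip u{w'}'w\quad(u\in V').$$
Every $V'$ occurs exactly once, and $w$ is cyclic exactly when $w'$ is. Since $\frac12\tr X^2=\frac12\tr X'^2+\ip{w'}{w'}'$, the action $\sigma_2$ becomes $\sigma_1\sigma_2$.

In the even linear model we fix $v=e_1$ and $r=te_1^{\mathsf t}$ by Frobenius descent, and put $\bA'=A$. If $\bA'$ is normal then so is $(A,v,r)$. The claim about $\sigma_2$ is immediate.

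In the odd linear model put $(A',v',r')=(A-vr/t,\,v,\,r/t)$. Proposition \ref{K}(b), applied to the substitution $[\tilde\tau(t),\tA';v',tr']$, gives an equivariant surjection with the required effect on $\sigma_2$. We have to compare signs at normal points. Put $c=\det A'$. By (C1) we have $s(A')=u\,s(\mathsf w)\tau'(c)\,u'$, where $\tau'$ is a homomorphic lift of $c\mapsto\operatorname{diag}(1,\dots,1,c)$. Since $ue_1=e_1$, we get
$$[\tilde\tau(t),s(A');e_1,tr']=(t,c)\;u\,\tilde\bA_0\,\tau'(c)\,u''.$$
Here $u''\in N_{n+1}$, and $\tilde\bA_0$ is a fixed lift of a fixed Hessenberg matrix. Two homomorphic lifts of a one-parameter subgroup differ by a quadratic character. So by (C1) the right side is $s(\bA)$ times a sign that depends only on $t$ and $[c]$. By Proposition \ref{K}(a) we can absorb this sign into the surjection.

Finally put $M(y)=\sum_{j\ge0}m_jy^{-j-1}$ and $\chi(x)=x^{N-2n}P(x^2)$. In all three cases the Schur complement formula gives
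$$M(y)=\frac{t}{y\,(1-M'(y))},\qquad\chi(x)=x\,(1-M'(x^2))\,\chi'(x).$$
So the two models induce the same identification of invariants.
\end{proof}

\begin{proposition}\label{compat}
If $I(f)=J(\ff)$, then $I(\sigma_i(x)f)=J(\sigma_i(x)\ff)$ for $i=1,2$ and all $x\in\Mp$.
\end{proposition}
\begin{proof}
We start with $\sigma_1$. By density we may fix a separable $P$ with $P(0)\ne0$. Put $L=F[y]/(P)$ and $K=L[x]/(x^2-y)$. Let $A$ be the companion matrix of $P$, and identify $F^n$ with $L$ so that $e_1=1$.

Let $N$ be even. Write $m_j=\tr_{L/F}(y^j\beta)$, so that the regular points over $P$ are the $\beta\in L^\times$. Each conjugacy class of $X$ over $P$ is represented by multiplication by $x$ on $V=K$, with the form $\tr_{L/F}(cN_{K/L}w)$ for some $c$. Its centralizer is $K^1$. By Frobenius descent, the restriction of $I(f)$ is a sum of functions \eqref{ell}.

On the linear side identify $F_n$ with $L$ by the trace form. The points $(A,1,\beta)$ are normal. By Frobenius descent and (C3), the restriction of $J(\ff)$ is a function \eqref{hyp}. By Theorem \ref{rankone}, both restrictions are $\sigma_1$-equivariant maps to $\mathcal I$, which is what we need.

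Let $N$ be odd. Write $m_0=\delta+\tr_{L/F}\beta$ and $m_j=\tr_{L/F}(y^j\beta)$ for $j\geq1$. The regular points over $P$ are the $(\beta,\delta)\in L^\times\times F^\times$. Now $V$ is the orthogonal sum of $K$ and a line. By Theorem \ref{rankone} and (E3), the restriction of $I(f)$ is an equivariant map to $\mathcal I\otimes\cK_1$.

On the linear side apply Proposition \ref{K}(b) with $A$ as the invertible block. The Schur complement is $\delta=d-rA^{-1}v$, and the quadratic form is $rA^{-1}v$. For $v=e_1$ the element $[s(A),\tilde\tau(\delta);r,v]$ has the form $u\,\tilde\tau(\delta)\,\tilde\bA_0$, with $u\in N_{n+1}$ and $\tilde\bA_0$ a fixed lift of $\sm10{e_1}A$. By (C1) it equals $s(\bA)$ up to a constant sign. So by Frobenius descent, (C2) and (C3), the restriction of $J(\ff)$ is also an equivariant map to $\mathcal I\otimes\cK_1$.

For $\sigma_2$ we use induction on $N$. By Lemma \ref{res}, and the proposition for both actions at level $N-1$, the identity holds on each set $\{m_0=t\}$ with $t\ne0$. Their union is dense.
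\end{proof}

So $\cD$ is stable under $\sigma_1$ and $\sigma_2$. From now on we assume Theorem \ref{lie} at level $N-1$.

\begin{proposition}\label{cone}
The elements of $\cD$ are supported on $\{m_0=0\}$ and are fixed by $\sigma_1$. If $N$ is odd, then $\cD=0$.
\end{proposition}
\begin{proof}
Fix $t\neq0$. By Lemma \ref{res} and the induction hypothesis, for each test function in one model there is one in the other with the same orbital integrals on $\{m_0=t\}$.

Both integrals are invariant under the scaling $(P,m_j)\mapsto(P,c^2m_j)$ for $c$ near $1$. Indeed, this scaling is induced by $w\mapsto cw$, by $r\mapsto c^2r$, or by left multiplication of $s(\bA)$ by $\tilde\tau(c^2)$. So the two integrals agree for all $m_0$ near $t$. By a partition of unity, every test function supported on $\{m_0\ne0\}$ is transferable.

Hence $\sigma_1(\mathbf n(F))$ acts trivially on $\cD$, and so does the whole group. For odd $N$ this group acts genuinely, so $\cD=0$.
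\end{proof}

\section{Automorphisms}\label{auto}

Let $N=2n>0$. We now use one notation for both models. In the orthogonal model put $\fg=\mathfrak o(V)$ and $E=V$. In the linear model put $V=F^n$, $\fg=M_n$ and $E=F^n\times F_n$, and write $(X,w)$ for $(A,(v,r))$. For a polynomial $g$ put
$$g\cdot w=g(X^2)w,\qquad\text{respectively}\qquad g\cdot w=(g(A)v,\,rg(A)).$$

\begin{definition}
Let $g$ be the square of a polynomial in $F[y]$. On the open set where $P$ is coprime to $g$, define $\rho_g(X,w)=(X,g\cdot w)$. In the linear model the lift $\tA$ is left unchanged.
\end{definition}

This is the automorphism of \cite{Mez}. It commutes with $G$, and it induces the same map on invariants in both models. It is clearly compatible with $I$.

It is also compatible with $J$. To see this we may assume that $P$ is separable. Conjugation by $g(A)$ takes $(s(A),g(A)e_1,rg(A))$ to $(s(A),e_1,rg(A)^2)$, with no sign, by (C3) and because $g$ is a square. The second point is normal. Thus $\rho_g$ and its inverse preserve transferability, and they act on the part of $\cD$ that lies over the open set above.

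\begin{proposition}\label{R}
The elements of $\cD$ are supported on $R=\{m_j=0\text{ for all }j\}$.
\end{proposition}
\begin{proof}
Take a point in the support of an element of $\cD$, and let $m$ be the functional $y^j\mapsto m_j$ on $F[y]/(P)$. Apply $\rho_g$ with $g=g_0^2$, and then Proposition \ref{cone}. We get $m(g_0^4)=0$ for every unit $g_0$ of $F[y]/(P)$. These fourth powers span the algebra.
\end{proof}

\begin{definition}
Let $\phi_w$ be the operator $u\mapsto\ip uww$. For $\lambda\in F$, define on the open set $\{1+\lambda m_0\ne0\}$
$$\mu_\lambda(X,w)=\big((1+\lambda\phi_w)X(1+\lambda\phi_w),\,w\big),\qquad\mu_\lambda(\tA,v,r)=(\tilde k^2\tA,\,v,\,r).$$
Here $\tilde k$ is either lift of $k=1+\lambda vr$.
\end{definition}

Both maps are equivariant automorphisms. The second acts on test functions because left translation is smooth. They induce the same map on invariants. Indeed, where $m_0\ne0$, in the notation of Lemma \ref{res}, both fix $P'$ and multiply $M'$ by $(1+\lambda m_0)^2$.

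At a normal point we have $k=u\,\tau(1+\lambda m_0)$ with $u\in N_n$. So $k^2A$ is Hessenberg, and $\tilde k^2s(A)=s(k^2A)$ by (C1). Thus $\mu_\lambda$ preserves transferability and acts on $\cD$.

On $\{m_0=0\}$ we have $\mu_\lambda(X,w)=(X+\lambda\Delta(X,w),w)$, where
$$\Delta(X,w)=\phi_wX+X\phi_w,\qquad\text{respectively}\qquad\Delta(X,w)=2vrA.$$
More generally, for any polynomial $g$ define on $R$
$$\mu^g_\lambda(X,w)=(X+\lambda\Delta(X,g\cdot w),\,w).$$
In the linear model this is left multiplication by a unipotent element, which we lift canonically.

\begin{proposition}\label{muinv}
Let $\Xi\in\cD$ be supported on the fiber over one polynomial $P$. Then $\Xi$ is fixed by $\mu_\lambda^g$ whenever $g$ is a limit of squares of units in $F[y]/(P)$.
\end{proposition}
\begin{proof}
By Proposition \ref{cone}, the dilation $w\mapsto tw$ acts on $\cD$ by a scalar. It conjugates $\mu_\lambda$ to $\mu_{t^{\pm2}\lambda}$. So $\mu_\lambda$ and $\mu_{t^2\lambda}$ agree on $\cD$ for every $t$. A given test function on $R$ is fixed by $\mu_{t^2\lambda}$ for small $t$. Hence $\mu_\lambda$ is trivial on $\cD$.

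On $R$, the operator $X+\lambda\Delta(X,g\cdot w)$ has the same characteristic polynomial as $X$. It agrees with $X$ on $F[X]w$, respectively on $F[A]v$ and $rF[A]$. Therefore $\mu_\lambda^g=\rho_g^{-1}\mu_\lambda\rho_g$ when $g$ is the square of a unit, and such a map fixes $\Xi$. For a given test function $f$ on the part of $R$ over $P$, the function $f\circ\mu^g_\lambda$ is locally constant in $g$. So we may pass to the limit.
\end{proof}

\section{Stratification}\label{strat}

The following two claims, in both models, are proved in the next section. In each of them $\Xi$ is a $G$-invariant distribution supported on the part of $R$ over one polynomial $P$ of degree $n>0$. It is assumed to be fixed by $\sigma_1$ and by every $\mu_\lambda$.

\begin{claim}\label{inv}
If $P(0)\ne0$, then $\Xi=0$.
\end{claim}

\begin{claim}\label{nil}
If $P=y^n$ and $\Xi$ is also fixed by $\sigma_2$, then $\Xi=0$.
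\end{claim}

\begin{proof}[Proof of Theorem \ref{dist}]
By Proposition \ref{cone} we may assume that $N=2n>0$. Let $\Xi\in\cD$ be supported over $P=y^kP''$, where $P''(0)\ne0$ and $\deg P''>0$. On this fiber $V=V'\oplus V''$, with $X$ nilpotent on $V'$ and invertible on $V''$.

Apply Frobenius descent to each of the finitely many open orbits of such decompositions. This turns $\Xi$ into a distribution on a product of two fibers, one over $y^k$ and one over $P''$. In the linear model the sheaf is also a product, by Proposition \ref{K}(b).

Let $g$ be the idempotent of $F[y]/(P)$ that projects onto $V''$. It is a limit of squares of units. By Proposition \ref{muinv}, $\Xi$ is fixed by $\mu^g_\lambda$, and this is the map $\mu_\lambda$ of the second factor.

By Proposition \ref{R}, the moments of the second factor vanish on the support. So $\Xi$ is fixed by $\sigma_1''(\mathbf n(t))$, where $\sigma_1''$ is the action on that factor. It is also fixed by $\sigma_1=\sigma_1'\sigma_1''$. Hence it is fixed by all the conjugates of $\sigma_1''(\mathbf n(t))$, that is, by $\sigma''_1$. Pair $\Xi$ with any test function on the first factor. Claim \ref{inv} shows that the result is zero, so $\Xi=0$.

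By the localization principle, every element of $\cD$ is now supported over $P=y^n$. Then $\sigma_2(\mathbf n(F))$ acts trivially on $\cD$. Since $\cD$ is stable under $\sigma_2$, the whole group acts trivially. Claim \ref{nil} gives $\cD=0$.
\end{proof}

We now reduce the claims to one stratum. Suppose that $\Xi\ne0$. The fiber over $P$ in $\fg$ is a finite union of geometric conjugacy classes, described by elementary divisors. Let $\cC$ be the set of $F$-points of a class of largest dimension among those that meet the projection of $\operatorname{supp}\Xi$. Then $\cC\times E$ meets the support in an open subset, so we may restrict $\Xi$ to it.

The set $\cC$ is a finite union of open $G$-orbits, with unimodular stabilizers $G_X$. For $X\in\cC$, Frobenius descent gives a distribution $\Xi_X$ on $E$, invariant under $G_X$ and $\sigma_1$. In the linear model it takes values in the dual of the stalk of $\cK_n$ at $X$. Let $\cZ$ be the commutant of $X$ in $\operatorname{End}V$.

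\begin{lemma}\label{Q}
The distribution $\Xi_X$ is supported on the set $Q_X$ of those $w$ for which $\ip{ZXw}{w}=0$, respectively $rZAv=0$, for all $Z\in\cZ$.
\end{lemma}
\begin{proof}
If $(X,w)$ is in the support, then so is $\mu_\lambda(X,w)$. By the choice of $\cC$, we have $X+\lambda\Delta(X,w)\in\cC$ for small $\lambda$. So $\Delta(X,w)\in[X,\fg]$, and therefore $\tr(Z\Delta(X,w))=0$ for all $Z\in\cZ$. This trace is twice the expression in the statement.
\end{proof}

Write $V=\bigoplus V_j$, with $V_j\cong F[x]/(\pi_j^{k_j})$ and $\pi_j$ irreducible. A $\cZ$-stable subspace has the form $\bigoplus\pi_j(X)^{c_j}V_j$ with $0\le c_j\le k_j$, so there are finitely many of them. Put $d_j=k_j-c_j$. The natural surjections and injections between the blocks show that
\begin{equation}\label{mono}
\pi_i=\pi_j\ \text{ and }\ k_i\ge k_j\quad\Longrightarrow\quad c_i\ge c_j\ \text{ and }\ d_i\ge d_j.
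\end{equation}

\section{Handling a single stratum: proof of Claims \ref{inv} and \ref{nil}}\label{single}

We keep the notation of the previous section, and choose $X\in\cC$ with $\Xi_X\ne0$. In each case we derive a contradiction.

\subsection{Invertible classes}
Here the stalks are lines. Since $X$ is invertible, $Q_X$ is a finite union of totally isotropic subspaces of $E$. In the orthogonal model these are the isotropic $\cZ$-stable subspaces $H\subset V$. In the linear model they are the spaces $H\times H^\perp$ with $H$ stable under $\cZ$. The Fourier transform of $\Xi_X$ is a multiple of $\Xi_X$. By Lemma \ref{iso}, $\Xi_X$ is a combination of Haar measures on the Lagrangian subspaces among them.

We claim that only one Lagrangian can occur, namely the one with $c_j=d_j$ for all $j$. In the orthogonal model, if $\pi_j(-x)=\pm\pi_j(x)$, passing to the orthogonal complement exchanges $c_j$ and $d_j$, so they are equal. In all other cases $G_X$ contains the element that acts by $t$ on $V_j$ and by $t^{-1}$ on the dual block. It acts on the stalk by a sign, and it scales the Haar measure by $|t|^{(d_j-c_j)\deg\pi_j}$. So again $c_j=d_j$.

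Thus every $k_j$ is even, and $\Xi_X$ is a multiple of the Haar measure on $\Lambda_X=H_X$, respectively on $\Lambda_X=H_X\times H_X^\perp$. Here
$$H_X=\bigoplus_j\pi_j(X)^{k_j/2}V_j=\sum_{\pi,i}\pi(X)^i\ker\pi(X)^{2i}.$$
The same applies at every point of $\cC$. So the absolute value $|\Xi|$ of the restriction of $\Xi$ is a positive measure on the manifold $\widetilde\cC=\{(X',w):X'\in\cC,\ w\in\Lambda_{X'}\}$, with locally constant density. It is $G$-invariant. It is preserved by $\mu_\lambda$ wherever both a point and its image lie in $\widetilde\cC$.

Put $H=H_X$ and $\Lambda=\Lambda_X$. Let $\mathfrak l\oplus\fu$ be the parabolic subalgebra that stabilizes $H$. Its nilradical $\fu$ is abelian, and we write $\fu^-$ for the opposite one. Write $X=X_0+Y_0$ with $X_0\in\mathfrak l$ and $Y_0\in\fu$.

\begin{lemma}
The set $\Omega=\{Y\in\fu:X_0+Y\in\cC\}$ is Zariski open, and $H_{X_0+Y}=H$ for $Y\in\Omega$.
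\end{lemma}
\begin{proof}
Let $X'=X_0+Y$. On both $H$ and $V/H$ it has the elementary divisors $\pi_j^{k_j/2}$. Fix an irreducible polynomial and write $\pi$ for its value at $X'$. Let $\kappa(i)$ be the dimension of $\ker\pi^i$ on $H$, or equivalently on $V/H$.

The operator $\pi^{i+i'}$ maps $\{u:\pi^iu\in H\}$, of dimension $\dim H+\kappa(i)$, into $\pi^{i'}H$, of dimension $\dim H-\kappa(i')$. So $\dim\ker\pi^{i+i'}\ge\kappa(i)+\kappa(i')$. Equality for all $\pi$, all $i$ and $i'\in\{i,i+1\}$ says exactly that $X'$ has the elementary divisors $\pi_j^{k_j}$. This is an open condition. When it holds, we get $\pi^i\ker\pi^{2i}\subset H$. So $H_{X'}\subset H$, and the two have the same dimension.
\end{proof}

Let $\cC_0$ be the orbit of $X_0$ under the Levi subgroup. By the lemma, the map
$$(Y^-,X_1,Y,w)\mapsto\exp(Y^-)\cdot(X_1+Y,w)$$
gives coordinates on $\widetilde\cC$, defined on an open subset of $\fu^-\times\cC_0\times\fu\times\Lambda$. Take the product of Haar measures and an invariant measure on $\cC_0$. Let $\delta(Y)$ be the density of $|\Xi|$ at $(0,X_0,Y,w)$. It is defined for $Y\in\Omega$, it does not depend on $w$, and $\delta(Y_0)\ne0$.

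In these coordinates $\mu_\lambda$ translates $Y$ by $\lambda\Delta(X_1,w)$. At $Y^-=0$, the element $\exp Y'$ with $Y'\in\fu$ translates $Y$ by $[Y',X_1]$. Both maps have Jacobian $1$. So $\delta$ is invariant under translation along the lines $F\Delta(X_0,w)$ and $F[Y',X_0]$, as long as both endpoints lie in $\Omega$.

These lines span $\fu$. In the linear model $\fu=H\otimes H^\perp$, and the elements $v\otimes rX_0$ already span it. In the orthogonal model $\fu=\bigwedge^2H$. Polarizing $X_0w\wedge w$ gives $X_0w\wedge w'-w\wedge X_0w'$, and the brackets give $X_0w\wedge w'+w\wedge X_0w'$. Since $X_0$ is invertible, these span.

Choose a basis $Y_1,\dots,Y_b$ of $\fu$ on such lines. Consider the points $Y_0+\sum\lambda_iY_i$ all of whose initial partial sums lie in $\Omega$. They form a Zariski open neighborhood of $Y_0$, and $\delta$ is constant on it. Therefore $\delta(t^2Y_0)=\delta(Y_0)$ for all but finitely many $t$.

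On the other hand, take the central element of the Levi subgroup that acts by $t$ on $H$ and by $t^{-1}$ on $V/H$. It acts on $\fu^-$, $\cC_0$, $\fu$ and $\Lambda$ by $t^{-2}$, $1$, $t^2$ and $t$. Hence $|t|^{\dim\Lambda}\delta(t^2Y_0)=\delta(Y_0)$. This is a contradiction, and Claim \ref{inv} follows.

\subsection{Nilpotent classes}
Since $\Xi$ is fixed by the torus of $\sigma_2$, it is homogeneous in $X$. For $c$ a fourth power, replacing a test function $f(X,w)$ by $f(cX,w)$ multiplies $\Xi(f)$ by a scalar of absolute value $|c|^{-\eta}$. In the orthogonal model $\eta=\frac12\dim\fg$. In the linear model $\eta=n(2n-1)/4$, by the normalization of $\cB_\xi$ and because square scalars act trivially on $\theta_{2n}$.

Let $h$ be a cocharacter of $G$ with $h(t)Xh(t)^{-1}=t^\nu X$, and let $t$ be a fourth power. The map
$$\gamma_t(X',w)=\big(t^{-\nu}h(t)X'h(t)^{-1},\,h(t)w\big)$$
fixes $X$. It acts on test functions by $f\mapsto f\circ\gamma_t^{-1}$. On the tangent space $\fg/\fg_X$ of $\cC$ it scales the symplectic form $\tr(X[\cdot,\cdot])$ by $t^{-\nu}$. So its determinant there is $t^{-\nu\dim\cC/2}$. By Frobenius descent,
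\begin{equation}\label{degree}
\Xi_X\circ\gamma_t=\epsilon_t\,|t|^{\nu(\frac12\dim\cC-\eta)}\,\Xi_X,\qquad|\epsilon_t|=1.
\end{equation}
We now compute this eigenvalue in a second way.

\subsubsection{The orthogonal model}
Take $h$ from an $\mathfrak{sl}_2$-triple, so that $\nu=2$, and grade $V$ by the weights of $h$. We claim that $Q_X\subset V_{\ge0}$.

Suppose that the lowest non-zero component of $w$ has weight $-i<0$. Choose an isotypic summand $M\otimes S$ of $V$, with $S$ an irreducible $\mathfrak{sl}_2$-module, in which this component has a non-zero part $m\otimes u$. Take $Z=T\otimes X^{i-1}$ on that summand, and $Z=0$ on the others. Then $ZX$ has weight $2i$, so
$$\ip{ZXw}{w}=\ip{Tm}{m}\ip{X^iu}{u}.$$
This is non-zero for a suitable $T\in\operatorname{End}M$, which proves the claim.

So $\Xi_X$ and its Fourier transform are supported on $V_{\ge0}$. Hence $\Xi_X$ is the product of a Haar measure on $V_{>0}$ and a distribution on $V_0$. Its eigenvalue is $|\det(h(t)|_{V_{>0}})|$, a non-negative power of $|t|$. In \eqref{degree} the exponent is $\dim\cC-\dim\fg<0$. This is a contradiction.

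\subsubsection{The linear model}
Take $X=A$ in Jordan form, with $m$ blocks $V_j$ of sizes $k_j$. Let $\hat\Xi$ be the Fourier transform of $\Xi_A$ in the variable $r$. It is a distribution in $(v_1,v_2)\in V\times V$, and its $\sigma_1$-invariance means invariance under the linear action of $SL_2(F)$ on the pair.

Let $H$ be maximal among the subspaces $\cZ v_1$, for $(v_1,v_2)$ in the support. Put $\Omega=\{v:\cZ v\supset H\}$ and $H^\circ=\Omega\cap H$. The set $\Omega$ is open, because there are finitely many $\cZ$-stable subspaces. Also $H^\circ+AH=H^\circ$, because $A$ is nilpotent and central in $\cZ$.

On $\Omega\times V$ the support has $v_1\in H^\circ$. It also has $v_2\in H$, since $(v_1+cv_2,v_2)$ is in the support and lies in $\Omega\times V$ for small $c$. By Lemma \ref{Q}, on this open set $\hat\Xi$ is invariant under translating $v_2$ by $AH$. The same statements hold with the two variables exchanged. The support meets $\Omega\times\Omega$, since we can replace $v_2$ by $v_2+cv_1$ with $c$ large.

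So on $\Omega\times\Omega$ the distribution $\hat\Xi$ is non-zero. There it is the product of a Haar measure on $(AH)^2$ and a distribution $\Xi_0$ on an open subset of $(H/AH)^2$.

Write $H=\bigoplus A^{c_j}V_j$ and $d_j=k_j-c_j$. Grade $V$ by giving the generator of $V_j$ degree $-c_j$ and giving $A$ degree $1$. Let $h$ be the corresponding cocharacter, so $\nu=1$. Then $H=V_{\ge0}$ and $AH=V_{>0}$, and $h$ acts trivially on $H/AH$. The Haar measure and the Fourier transform together contribute to the eigenvalue the factor
$$|\det(h(t)|_{AH})|^2\,|\det h(t)|^{-1}=|t|^{b},\qquad b=\sum_i|i|\dim V_i^{gr}\ge0,$$
where $V_i^{gr}$ is the part of degree $i$.

It remains to find the contribution of the stalk. The group $\gamma_t$ acts on it through the pair $(g_1,g_2)=(t^{-1}h(t),h(t))$ of Proposition \ref{K}(c). Here
$$g_1'=\operatorname{diag}(t^{-c_j-1}),\qquad g_2'=\operatorname{diag}(t^{d_j-1}).$$

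Suppose that $c_i>c_j$. Then $k_i>k_j$ by \eqref{mono}. The surjection $V_i\to V_j$ is an element $Z\in\cZ$ of positive degree. It induces an elementary matrix on $\operatorname{coker}A$ and zero on $\ker A$. Similarly, if $d_i>d_j$, the injection $V_j\to V_i$ has positive degree. It induces an elementary matrix on $\ker A$ and zero on $\operatorname{coker}A$.

The elements $1+cZ$ lie in $G_A$ and act trivially on $H/AH$. So the values of $\Xi_0$ are functionals on the stalk that are invariant under all of them. By Proposition \ref{K}(c), these functionals factor through a Jacquet module of $\theta_{2m}$. Its unipotent radical is generated by $u(M_m)$ and by the positive-degree root subgroups of $GL(\ker A)\times GL(\operatorname{coker}A)$. The element $g_2'\oplus g_1'$ is central in the corresponding Levi subgroup. Its modulus character is $|t|^{e}$, where by \eqref{mono}
$$e=\sum_{i,j}(c_i+d_j)+\sum_{i<j}\big(|c_i-c_j|+|d_i-d_j|\big)=mn+\sum_{i<j}|k_i-k_j|.$$
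Put $\zeta=\dim\cZ=\sum_{i,j}\min(k_i,k_j)$. Then $\zeta=mn-\sum_{i<j}|k_i-k_j|$, so $e=2mn-\zeta$. Also $|\det g_2'/\det g_1'|=|t|^n$. By (E1) and Proposition \ref{K}(c), the stalk contributes the exponent
$$\frac{2mn-\zeta}{4}-\frac{n(2m-1)}{4}=\frac{n-\zeta}{4}.$$

The total exponent is therefore $b+(n-\zeta)/4$. Since $\dim\cC=n^2-\zeta$, the exponent in \eqref{degree} is $(n-2\zeta)/4$. The difference is $b+\zeta/4>0$, a contradiction. This proves Claim \ref{nil}, and with it Theorems \ref{dist}, \ref{lie} and \ref{main}.

\appendix

\section{The local structure of the exceptional representation}\label{appA}

We prove Proposition \ref{K}. The ingredients are the results of \cite{Kap}; compare the Jacobi quotient in \cite{MW}.

The element $u(Z)$ multiplies $\cB_\xi$ by $\psi(\tr AZ)$. This makes $\theta_{2n}$ and $\cK_n$ into $l$-sheaves on $M_n$. Right translations come from $\tG_n\oplus1$. By the uniqueness of $\ell$, the elements $\tilde h^\Delta$ act on $\ell$ by a character. This character is unitary, and it is trivial on unipotent elements. So by (C2), $\tilde h^\Delta$ acts on $\cK_n$ as $\cB\mapsto\cB\circ\T_h$, up to this character.

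For scalar $h$ we obtain multiplication by the quadratic characters of $\det A$, by (C3). These operators commute with the preimage of $SL_{2n}(F)$. Left translations are compositions of the operators above. Changing $\psi$ amounts to a left translation. This proves (a), apart from injectivity.

For (b), a permutation $\T_h$ reduces us to the standard splitting. Number the blocks of $F^{2n}=F^k\oplus F^m\oplus F^k\oplus F^m$ from $1$ to $4$. Consider the two-step unipotent group formed by the blocks $(1,2)$, $(1,4)$, $(2,3)$, $(4,3)$ and the center $(1,3)$. It is normalized by the group $\tG_{2m}$ acting on the blocks $2$ and $4$.

By the Stone--von Neumann theorem, the coinvariants of $\theta_{2n}$ under the center, twisted by $\psi\circ\tr$, have the form $\omega\otimes\pi$. Here $\omega$ is the Heisenberg representation with its unitary geometric action of $G_{2m}$. Taking coinvariants under the Lagrangian subgroup $(1,2),(1,4)$ gives $|\det|^{-k/2}\pi$. So $\pi\cong\theta_{2m}$ by (E2).

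Realize $\omega$ in the Schr\"odinger model for the Lagrangian subgroup $(1,4),(2,3)$. It consists of Schwartz functions $\Phi(b,c)$, where $c$ is the $(1,2)$ block and $-b$ is the $(4,3)$ block. The functional $\ell$ factors as evaluation at $0$, tensored with the functional $\ell$ of $\theta_{2m}$. The element $\tA_2$ of block $2$ acts on evaluation at $0$ by $|\det A_2|^{k/2}$. Also $\ell$ is invariant under $\sm10b1^\Delta$. Therefore, if $\xi$ maps to $\Phi\otimes\xi'$, then
$$\cB_\xi([1,\tA_2;b,c])=\Phi(b,c)\,\cB_{\xi'}(\tA_2).$$
The powers of $|\det A_2|$ agree because $-(2n-1)/4+k/2=-(2m-1)/4$.

For the block $SL_2\subset G_{2m}$, this model of $\omega$ is the Schr\"odinger model of a dual pair, and $\mathbf n(t)$ acts by $\psi(t\tr bc)$. This proves (b) for $\tA_1=1$. For general $\tA_1$ we have $[\tA_1,\tA_2;b,c]=[1,\tA_2;bA_1^{-1},c]\,\tA_1$. So we apply the same argument to $\theta_{2n}(\tA_1\oplus1)\xi$, which is locally constant in $\tA_1$.

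The same construction identifies the stalk of $\theta_{2n}$ at $1_k\oplus A_2$ with the stalk of $\theta_{2m}$ at $A_2$. Suppose that $\xi\mapsto\cB_\xi$ has a non-zero kernel. The kernel consists of the sections supported on singular matrices, and it is stable under the Levi subgroup. Let $k<n$ be the largest rank at which one of its elements has a non-zero germ. We may take that point to be $1_k\oplus0$. Evaluating at $b=c=0$ gives a non-zero vector of $\theta_{2m}$ supported at $A_2=0$, that is, a vector fixed by $u(M_m)$. Being smooth, it is fixed by a whole root copy of $\Mp$. This is impossible, because $\theta_{2m}$ is genuine. So (a) holds.

For (c), left and right translations by permutation matrices reduce us to $A=1_k\oplus0$. A germ at $A$ is determined by its restriction to the matrices $1_k\oplus A_2$ with $A_2$ small. The pairs that fix $A$ are
$$g_1=\begin{pmatrix}a&*\\0&g_1'\end{pmatrix},\qquad g_2=\begin{pmatrix}a&0\\ *&g_2'\end{pmatrix}.$$
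The starred entries act trivially on germs. Indeed $\sm1x01\sm100{A_2}=\sm100{A_2}\sm1{xA_2}01$, where $xA_2$ is small, and similarly on the other side. If $a$ is unipotent, or diagonal with square entries, then it acts trivially by (C2). What is left is $\cB\mapsto\cB(g_1'^{-1}\cdot g_2')$ on $\cK_m$. Moving $g_1'$ to the second block by the equivariance of $\ell$, and keeping track of the normalizing power of $|\det|$, gives (c). \qed

\section{Distributions on a union of isotropic subspaces}

\begin{lemma}\label{iso}
Let $I_1,\dots,I_k$ be totally isotropic subspaces of a quadratic space $E$. Suppose that a distribution $\xi$ and its Fourier transform are both supported on $\bigcup I_j$. Then $\xi$ is a linear combination of Haar measures on those $I_j$ that are Lagrangian.
\end{lemma}
\begin{proof}
We may assume that no $I_j$ contains another. Write $T_u$ for translation by $u$. The condition on the Fourier transform gives
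\begin{equation}\label{diff}
\prod_j(T_{u_j}-1)\,\xi=0\qquad\text{for all }u_j\in I_j^\perp.
\end{equation}

Suppose that $I_1$ is Lagrangian, and put $I_1^\circ=I_1\setminus\bigcup_{j\ne1}I_j$. Take $x,x'\in I_1^\circ$ and put $u_1=x-x'$. For $j\neq1$ we have $I_j^\perp\not\subset I_1$. So we can choose small $u_j\in I_j^\perp$ for $j\ne1$ such that no non-empty sum of them lies in $I_1$. Near $x$ and near $x'$, the distribution $\xi$ is supported on $I_1$. So near $x$, equation \eqref{diff} reduces to $(T_{u_1}-1)\xi=0$. Hence $\xi$ is a multiple of the Haar measure near $I_1^\circ$.

Subtract these multiples for all the Lagrangian $I_j$. This preserves the hypothesis. The support now lies in a finite union of subspaces of dimension less than $\frac12\dim E$. If $\xi\ne0$, take such a union with the fewest members. It has a member $C$ containing a point $x$ of the support that lies in no other member. No $I_j^\perp$ is contained in $C$. So we can choose all the $u_j$ small, with no non-empty sum in $C$. Then \eqref{diff} says that $\xi$ vanishes near $x$, a contradiction.
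\end{proof}

\end{document}
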